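\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\A{\mathbf{A}}
\def\GL{\mathbf{GL}}
\def\GU{\mathbf{GU}}
\def\U{\mathbf{U}}
\def\SO{\mathbf{SO}}
\def\GSO{\mathbf{GSO}}
\def\GSp{\mathbf{GSp}}
\def\GSpin{\mathbf{GSpin}}
\def\HH{\mathbb{H}}
\def\VV{\mathbb{V}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\Eis{\mathrm{Eis}}
\def\Ind{\mathrm{Ind}}
\def\std{\mathrm{std}}
\def\Trd{\operatorname{Trd}}
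\def\Nrd{\operatorname{Nrd}}
\def\diag{\operatorname{diag}}

\title[Periods and central $L$-values]{On Periods and Central $L$-values for
$\GU_4\times\GU_2$ and $\GSpin_{2n}\times\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the degree $20$ central $L$-value attached to the strongly
tempered spherical pair $(\GU_4\times\GU_2,(\GU_2\times\GU_2)^0)$ is non-zero,
then the corresponding period is non-zero on a pure inner form, as conjectured
by Wan and Zhang. No condition is imposed on the number field or on the
ramification. We prove the converse for tempered packets. The main step is the
analogous implication in the Gan--Gross--Prasad conjecture for
$\GSpin_{2n}\times\GSpin_3$, for all $n\geq3$. It also gives this implication
for the Wan--Zhang model on $\GSO_8\times\GL_2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
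\tableofcontents

\section{Introduction}

The theorems of Waldspurger on toric periods \cite{Wa} and of Harris--Kudla on
trilinear periods \cite{HK} say that a central $L$-value is non-zero exactly
when a certain period is. In both, the $L$-function is computed on a
quasi-split group, while the period lives on an inner form which the proof has
to find. The conjectures of Gan--Gross--Prasad \cite{GGP} predict the same for
classical groups, and Wan--Zhang \cite{WZ} extended the prediction to ten
further strongly tempered models. This paper concerns their unitary model on
$\GU_4\times\GU_2$ and the family of Bessel periods on which it depends.

\subsection{The unitary linear period}\label{ss:period}
Let $E/F$ be a quadratic extension of number fields and $\A$ the adele ring of
$F$. For a quaternion algebra $D/F$, let $*$ be the involution of the second
kind on $B=D\otimes_FE$ which extends the main involution of $D$. For
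$t=t^*\in B^\times$, write $\langle t\rangle$ for the Hermitian space
$(B,x^*ty)$, and put
\[X_t=\langle1\rangle\oplus\langle t\rangle,\qquad
H_t=\{(h_1,h_2)\in\GU(\langle1\rangle)\times\GU(\langle t\rangle):
\nu(h_1)=\nu(h_2)\}\subset\GU(X_t),\]
where $\nu$ is the similitude character. The pairs
$(\GU(X_t)\times\GU(\langle1\rangle),H_t)$ are the pure inner forms of Model~2
of \cite{WZ}. The algebra $B$ need not be split.

Let $\pi$ be a globally generic cuspidal representation of $\GU_{2,2}$ and
$\sigma$ a cuspidal representation of $\GL_2$, with
$\omega_\pi\omega_\sigma=1$ on $\A^\times$. Since
$\GU(\langle1\rangle)=D^\times E^\times$, we can regard the Jacquet--Langlands
transfer $\sigma^D$ as a representation of $\GU(\langle1\rangle)$ with central
character $\omega_\pi^{-1}$. For $\Psi\in\sigma^D$ and a cusp form $\varphi$ on
$\GU(X_t)$ with central character $\omega_\pi$, set
\[\cP(\varphi,\Psi)=\int_{\A_E^\times H_t(F)\backslash H_t(\A)}
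\varphi(h_1,h_2)\Psi(h_1)\,dh.\]
The $L$-function of the model is
\[L(s,\pi\otimes\sigma,\rho_X)=L(s,\pi\otimes\sigma,\wedge^2\otimes\std_2)\,
L(s,\pi,\std),\]
where the second factor is the degree $8$ standard $L$-function of
$\pi|_{\U_{2,2}}$.

\begin{conjecture}[{\cite[Conjecture 1.9]{WZ}, Model 2}]\label{conj}
Let $\pi$ and $\sigma$ be tempered. Then
$L(\frac12,\pi\otimes\sigma,\rho_X)\neq0$ if and only if, for some $(D,t)$,
there is a member $\pi'$ of the packet of $\pi$ on $\GU(X_t)$ with
$\cP|_{\pi'\otimes\sigma^D}\not\equiv0$.
\end{conjecture}

For the split model on $\GL_4\times\GL_2$, Pollack--Wan--Zydor \cite{PWZ}
studied the passage from the period to the $L$-value. Cauchi and Gutierrez
Terradillos \cite{CG} proved the opposite implication for representations
unramified at every place. They left the unitary model open, and they noted
that treating inner forms would require an explicit transfer of Shimizu type
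for $\GL_4$.

The factor $\wedge^2\otimes\std_2$ belongs to the Bessel period for
$\GSpin_6\times\GSpin_3$. Non-zero Bessel periods are known to give non-zero
central values for orthogonal groups \cite{JZ} and for generic representations
of quasi-split $\GSpin$ groups \cite{Yan}. The opposite implication in
\cite{JZ} depends on a conjecture about residual representations. For
unconditional results when the small group is a torus see \cite{FM,Yan2}, and
for the trivial representation of $\SO_3$ see \cite{HaK}.

\subsection{Main Theorems}
We use near equivalence in place of global packets, so no endoscopic
classification is assumed. Throughout, $S$ is a finite set of places containing
those above $2$ and $\infty$, outside of which the given data are unramified.
Let $W_D$ be the hyperbolic skew-Hermitian space of rank $2$ over $B$. We say
that \emph{the packet of $\pi$ is tempered} if, for every $D$, all cuspidal
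representations of $\GU(W_D)$ nearly equivalent to $\pi$ are tempered.

\begin{thma}\label{A}
Let $\pi$ and $\sigma$ be as in \S\ref{ss:period}.
\begin{enumerate}
\item If $L^S(\frac12,\pi\otimes\sigma,\rho_X)\neq0$, there are a pair $(D,t)$
and a cuspidal representation $\pi'$ of $\GU(X_t)$, nearly equivalent to $\pi$,
such that $\sigma^D$ exists and $\cP|_{\pi'\otimes\sigma^D}\not\equiv0$.
\item If the packet of $\pi$ is tempered, the converse holds.
\end{enumerate}
\end{thma}

Part (1) assumes no temperedness. For tempered $\pi$ the factors at $S$ are
finite at $\frac12$, so Theorem \ref{A} gives Conjecture \ref{conj}, with
packets understood as above.

The main step holds in every rank. Fix $n\geq3$ and $d\in F^\times$. Let $D_0$
be the trace zero part of $D$ with the reduced norm, let $\HH$ be the
hyperbolic plane, and put
\[V_D=\HH^{n-2}\oplus Fe\oplus D_0,\qquad q(e)=d.\]
Let $G_D\supset\GSpin(V_D)$ be the extended Clifford group of
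\S\ref{ss:clifford}, and let $G$ be this group for split $D$; it is
quasi-split. There is a Bessel period $\cB(\varphi,\Psi)$ for cusp forms
$\varphi$ on $G_D$ and $\Psi$ on $D^\times=\GSpin(D_0)$.

\begin{thma}\label{B}
Let $\pi$ be a globally generic cuspidal representation of $G$ and $\sigma$ a
cuspidal representation of $\GL_2$, with $\omega_\pi\omega_\sigma=1$ on
$\A^\times$. If the degree $4n$ value $L^S(\frac12,\pi\times\sigma)$ is
non-zero, there are a quaternion algebra $D$ and a cuspidal representation
$\pi'$ of $G_D$, nearly equivalent to $\pi$, such that $\sigma^D$ exists and
$\cB|_{\pi'\otimes\sigma^D}\not\equiv0$.
\end{thma}

Every cuspidal representation of the quasi-split $\GSpin_{2n}$ occurs in the
restriction of one of $G$ \cite{LS}. Hence Theorem \ref{B} contains the same
statement for $\GSpin_{2n}\times\GSpin_3$, with arbitrary central character.
For $n=3$ and $d=1$ it is the existence assertion of
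\cite[Conjecture 1.2(1)]{CG}. For $n=4$, triality gives the following.

\begin{cora}\label{C}
Let $\pi$ be a globally generic cuspidal representation of split $\GSO_8$ with
$\omega_\pi\omega_\sigma=1$. If
$L^S(\frac12,\pi\otimes\sigma,\mathrm{HSpin}_8\otimes\std_2)\neq0$, then the
period of Model 8 of \cite{WZ} is non-zero on $\pi'\otimes\sigma^D$, for some
$D$ and some cuspidal $\pi'$ on $\GSO_4(D)$ nearly equivalent to $\pi$.
\end{cora}

We do not prove the Ichino--Ikeda type refinements of these statements. Nor do
we discuss the uniqueness of the inner form, which is a local question treated
in \cite{WZ}.

\subsection{Sketch of the proofs of Theorems \ref{A} and \ref{B}}
The integral of \cite{CG}, and of \cite{ACS} for general $n$, expresses
$L(\frac12,\pi\times\sigma)$ as the pairing of $\pi$ with a Klingen Eisenstein
series on $\GSp_4$ at its centre of symmetry. We move this pairing to an inner
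form with a kernel that depends on $\sigma$.

For each $D$ we construct a tower of small residual representations $\Theta_k$
in dimension $4k$, starting from $\Theta_1=\sigma^D\boxtimes1$. Each is a
Fourier coefficient of the next. The representation $\Theta_n$ transfers $\pi$
to $G_D$. Descending the tower identifies the Bessel period of the transfer
with the pairing of $\pi$ against a space $\cY_D$ of forms on $\GSp_4$, cut out
of $\Theta_2$. A count of irreducible constituents shows that the spaces
$\cY_D$ exhaust the Klingen Eisenstein series. This proves Theorem \ref{B}.
For Theorem \ref{A}, we lift from $\GU(W_D)$ to $\GU(X_t)$ by the theta
correspondence and compute $\cP$ with an integral which unfolds to $\cB$.

Kernels of this kind were introduced by Ikeda \cite{Ik2} and Ginzburg
\cite{Gi}, and Atobe \cite{At} related the resulting Miyawaki lifts on
symplectic groups to the Gan--Gross--Prasad conjecture. Letting a Siegel--Weil
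decomposition choose $D$ is the strategy of \cite{HK}, also followed in
\cite{CG}. The transfer between Shalika and linear periods follows Chen--Gan
\cite{ChG}. The integral of \S\ref{ss:newway} is of the type found by
Piatetski-Shapiro and Rallis \cite{PSR}.

\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item We fix a non-trivial character $\psi$ of $F\backslash\A$ and write
$[G']=G'(F)\backslash G'(\A)$. Induction is normalized.
\item Cuspidal representations are irreducible, unitary, and realized on smooth
vectors. Eisenstein series are formed with smooth sections and are continuous
in the section \cite{La}.
\item $\Sigma$ is the set of places where $\sigma_v$ is a discrete series, and
$\cD$ is the set of quaternion algebras split outside $\Sigma$. Thus
$\sigma^D$ exists exactly for $D\in\cD$, and $|\cD|=\max(1,2^{|\Sigma|-1})$.
\item If $G'$ is an inner form of the group carrying $\pi$, then $\cA_\pi(G')$
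is the space of smooth vectors in the closed span of the cuspidal
representations of $G'$ nearly equivalent to $\pi$.
\end{itemize}
Cusp forms and their Bessel coefficients decrease rapidly on the reductive
subgroups over which we integrate. So all our periods converge absolutely and
are continuous.

\begin{lemma}\label{complement}
Let $\Lambda$ be a non-zero continuous linear form on $\cA_\pi(G')$ which
vanishes on an invariant subspace $\cA_1$. Then $\Lambda$ is non-zero on an
irreducible subrepresentation orthogonal to $\cA_1$.
\end{lemma}
\begin{proof}
Convolution with a test function turns $L^2$-convergence into convergence of
smooth vectors. Hence a form vanishing on an invariant subspace vanishes on the
smooth vectors of its closure. The subspace $\cA_1$ and the irreducible
subrepresentations orthogonal to it span a dense subspace.
\end{proof}

\subsection{Extended Clifford groups}\label{ss:clifford}
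Let $(V,q)$ have even dimension at least $4$. Let $C_0(V)$ be its even Clifford
algebra, $\tau$ the reversal, and $Z(V)$ the centre, with conjugation
$z\mapsto\bar z$. Then $vz=\bar zv$ for $v\in V$. The extended Clifford group
\cite[\S13.B]{KMRT} is
\[\Omega(V)=\{c\in C_0(V)^\times: cVc^{-1}=z(c)V
\text{ for some }z(c)\in Z(V)^\times\}.\]
The element $z(c)$ is unique up to scalars, and $v\mapsto z(c)^{-1}cvc^{-1}$ is
a proper similitude with multiplier $N(z(c))^{-1}$. This makes $\Omega(V)$ a
central extension of $\mathbf{PGSO}(V)$ by $Z(V)^\times$, and the kernel of $z$
is $\GSpin(V)$. The map $c\mapsto c^\iota=\tau(c)^{-1}$ is an automorphism of
$\Omega(V)$, trivial on $\mathbf{Spin}(V)$.

We put $G_D=\Omega(V_D)$. By Hilbert 90, $z$ is of the form $z(c)$ as soon as
$N(z)$ is a multiplier of $V$. The space $V_D$ is Witt equivalent to
$D\oplus\langle d,-1\rangle$. So for $V_D$ this holds, rationally and
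adelically, when $N(z)$ is totally positive, and for all $z$ when $D$ is split.

If $\VV$ has trivial discriminant, write $Z(\VV)=Fe^+\times Fe^-$ and
$\Omega^+(\VV)=\Omega(\VV)/(e^++\GL_1e^-)$. Suppose that $\VV=V\oplus V'$, and
identify $z\in Z(V)$ with $z'\in Z(V')$ when $ze^+=z'e^+$. Put
\[J=\{(c,c')\in\Omega(V)\times\Omega(V'):z(c')=\overline{z(c)}\}.\]

\begin{lemma}\label{J}
The formula $(c,c')\mapsto cc'(e^++z(c)^{-1}e^-)$ defines a homomorphism
$J\to\Omega^+(\VV)$, which extends the product map on
$\GSpin(V)\times\GSpin(V')$.
\end{lemma}
\begin{proof}
Let $z=z(c)$ and $u=e^++z^{-1}e^-$. Vectors interchange $e^+$ and $e^-$, and
$ze^-=\bar z'e^-$. For $v\in V$ and $v'\in V'$ this gives
\[uvu^{-1}=(\bar ze^++z^{-1}e^-)v,\qquad
uv'u^{-1}=(z'e^++\bar z'^{-1}e^-)v'.\]
So $cc'u$ conjugates $\VV$ to $(N(z)e^++e^-)\VV$. Rescaling $z$ does not change
its class in $\Omega^+(\VV)$.
\end{proof}

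\subsection{Bessel coefficients}
For $x\neq0$ isotropic and $w\in x^\perp$, let
$n(x,w)=1+xw\in\mathbf{Spin}(V)$. These elements form the unipotent radical
$N(x)\simeq x^\perp/Fx$ of the stabilizer of $Fx$. For $y\in x^\perp/Fx$, put
\[\varphi_{x,y}(g)=\int_{[N(x)]}\varphi(n(x,w)g)\,\psi(-\langle w,y\rangle)\,dw.\]

A \emph{Bessel datum of length $\ell$} consists of mutually orthogonal
hyperbolic pairs $(x_i,x_i^*)$, for $1\leq i\leq\ell$, and an anisotropic
vector $x_{\ell+1}$ orthogonal to them. Let $V_i$ be the orthogonal complement
of the first $i$ pairs, and $V_\flat$ that of $x_{\ell+1}$ in $V_\ell$. The
\emph{$i$-th row} is the group $\{n(x_i,w):w\in V_i\}$, with the character
$\psi(\langle w,x_{i+1}\rangle)$. We write $\varphi^{(i)}$ for the Fourier
coefficient along the first $i$ rows.

The space $V_D$ has a datum of length $n-2$ with last vector $e$ and
$V_\flat=D_0$. We define
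\[\cB(\varphi,\Psi)=\int_{[\SO(D_0)]}\varphi^{(n-2)}(h)\Psi(h)\,dh.\]

\section{The Ikeda representations}

Fix $D\in\cD$ and let $\VV_k=\HH^{2k-2}\oplus D$.

\subsection{Construction}
We have $\Omega(\VV_1)=D^\times\times D^\times$. Let $e^+_1$ correspond to the
first factor, and let $\Theta_1=\sigma^D\boxtimes1$.

For $k\geq2$, write $\VV_k=\HH^2\oplus\VV_{k-1}$, and let $Q_k$ be the
stabilizer of an isotropic plane in $\HH^2$. Write elements of
$\Omega(\HH^2)=\GL_2\times\GL_2$ as $(a,b)$, so that the plane is stabilized
when $b$ is upper triangular. Let $e_a,e_b$ be the corresponding idempotents,
and set $e_k^+=e_ae_{k-1}^++e_be_{k-1}^-$.

By Lemma \ref{J}, the Levi subgroup $M_k$ of $Q_k$ in $\Omega^+(\VV_k)$ is the
quotient of $\{(a,b,c)\in J:b=\diag(b_1,b_2)\}$ by the split torus
$\{(x,y,x^{-1}e^++y^{-1}e^-)\}$. If $\Theta_{k-1}$ has central character
$\omega_\sigma$, the functions
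\[(a,b,c)\mapsto\Psi(a)f(c)|b_1/b_2|^s,\qquad\Psi\in\sigma,\ f\in\Theta_{k-1},\]
therefore form an automorphic representation $\sigma[s]\otimes\Theta_{k-1}$ of
$M_k$. The Weyl element in the variable $b$ changes $s$ to $-s$.

At a place where $D$ splits, let $L\subset\VV_k$ be a Lagrangian whose pure
spinor lies in the half-spin module of $e^+$. Let $\lambda$ be the character by
which its stabilizer $P_L$ acts on this spinor, and define $\mu$ by
$\tau(c)ce^+=\mu(c)e^+$.

\begin{proposition}\label{ikeda}
There are irreducible automorphic representations $\Theta_k$ of
$\Omega^+(\VV_k)$, with central character $\omega_\sigma$, having the following
properties.
\begin{enumerate}
\item Their constant terms along the groups $N(x)$ vanish.
\item For $k\geq2$, their constant terms along $Q_k$, restricted to $M_k(\A)$,
form a dense subspace of $\sigma[k-1]\otimes\Theta_{k-1}$.
\item If $v$ is finite and $\sigma_v=\chi_1\times\chi_2$ is unramified, then
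$\Theta_{k,v}$ is a subquotient of
$\mathcal I_k=\Ind_{P_L}\big(\chi_1(\lambda)\chi_2(\mu/\lambda)\big)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We follow the construction of Speh representations. Consider the Eisenstein
series induced from $\sigma[s_k]\otimes\dots\otimes\sigma[s_2]\otimes\Theta_1$
near the point $s_j=j-\frac12$. If $D$ is split, replace $\Theta_1$ by the
cuspidal datum $\sigma[s_1]$, of which it is the residue at $s_1=\frac12$.

Up to finitely many local operators, the rank one intertwining operators are
given by
\[\frac{L^S(s,\sigma\times\sigma^\vee)}{L^S(s+1,\sigma\times\sigma^\vee)}\
\ (s=s_i\pm s_j),\qquad
\frac{\zeta^S(2s_j)}{\zeta^S(2s_j+1)}\cdot
\frac{L^S(s_j-\frac12,\sigma\times\sigma^\vee)}
{L^S(s_j+\frac32,\sigma\times\sigma^\vee)},\]
where the last quotient is omitted for split $D$. The exponents of $\sigma_v$
are less than $\frac12$ in absolute value, so all local operators converge at
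our point. The singular hyperplanes through it are thus those of the simple
roots, and they are simple.

Let $\Theta_k$ be the iterated residue. Only the longest Weyl element
contributes to its cuspidal constant term. Hence $\Theta_k$ is non-zero, and it
is the tensor product of the local Langlands quotients.

No conjugate of the inducing Levi subgroup stabilizes an isotropic line, which
gives (1). For (2), factor the longest element as the Weyl element in $b$,
followed by the longest element of $M_k$. The first operator has only the pole
of the simple root outside $M_k$. The residue of the second is the one defining
$\Theta_{k-1}$. Comparing cuspidal constant terms, we see that the constant
term along $Q_k$ is a non-zero map to
$\Ind_{Q_k}(\sigma[\frac12-k]\otimes\Theta_{k-1})$. Since
$\delta_{Q_k}=|b_1/b_2|^{4k-3}$, irreducibility gives (2).

For (3), let $a_j$ be the variable of the $j$-th copy of $\sigma$. Choose $L$
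whose pure spinor is the tensor product of the highest weight vectors of the
$a_j$. On the diagonal torus, $\lambda$ is the product of the first entries of
the $a_j$, and $\mu/\lambda$ is the product of the second entries. The space
$L$ contains one line of the $j$-th isotropic plane and one line of its dual.
The exponents on these lines are $\pm(j-\frac12)$, and together they are the
exponents of the trivial representation of $\GL(L)$. So the spherical
representation $\Theta_{k,v}$ has the Satake parameter of $\mathcal I_k$.
\end{proof}

We also write $\Theta_k$ for the restrictions of these forms to $\GSpin$, and
for their transport along any isometry, proper or not.

\subsection{Fourier coefficients}

\begin{lemma}\label{fourier}
Let $f\in\Theta_k$.
\begin{enumerate}
\item $f_{x,y}=0$ unless $y$ is isotropic and non-zero.
\item Let $y$ be isotropic and non-zero, and $k\geq2$. Then $f_{x,y}$ is left
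invariant under the adelic unipotent radical of the stabilizer of the plane
$\Pi=Fx+Fy$. As $f$ varies, the restrictions of $f_{x,y}$ to
$\GSpin(\Pi^\perp/\Pi)$ form a dense subspace of $\Theta_{k-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $y=0$ is Proposition \ref{ikeda}(1). Now fix a place as in Proposition
\ref{ikeda}(3). By the localization principle, a twisted Jacquet module of
$\mathcal I_k$ vanishes if the character is non-trivial on the stabilizer of
every Lagrangian $L$. The corresponding global coefficient then vanishes too.

If $x\in L$, all of $N(x)$ stabilizes $L$. If $x\notin L$, the $n(x,w)$ with
$w\in L\cap x^\perp$ do, and these $w$ form a Lagrangian of $x^\perp/Fx$. So
for $y\neq0$ the character can be trivial on the stabilizer only if $y$ has a
representative in $L$. This proves (1).

For (2), expand $f_{x,y}$ along $\{n(y,w):w\in\Pi^\perp/\Pi\}$. If
$y+cx\in L$, all the elements $n(y+cx,w)$ stabilize $L$, so only the trivial
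character occurs. Thus $f_{x,y}$ is the $\GL_2$-Whittaker coefficient of the
constant term along $Q_k$, and Proposition \ref{ikeda}(2) applies.
\end{proof}

\section{The Miyawaki lift and its Bessel periods}

\subsection{The unramified correspondence}
Let $\VV_k=V\oplus V'$ with $\dim V'=\dim V+2r$, and let $v$ be a finite place
at which everything is unramified. The Lagrangians with $L\cap V=0$ form an
open dense set. Such an $L$ is the graph of an anti-isometry
$V\to X'^\perp/X'$, where $X'=L\cap V'$ has dimension $r$. By Witt's theorem,
those in one family form a single $\SO(V')(F_v)$-orbit. A section of
$\mathcal I_k$ is determined by its restriction to this orbit.

First let $r>0$. After twisting by an unramified character of $\mu$, we may
assume $\omega_{\sigma,v}=1$. Let $Q'$ be the stabilizer of $X'$. The modulus
characters of $P_L$ and $Q'$ both equal $|\det|^{2k-1}$ on $\GL(X')$. So we get
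an $\SO(V)\times\SO(V')$-equivariant embedding
\begin{equation}\label{embr}
\mathcal I_k\hookrightarrow
\Ind_{Q'}^{\SO(V')}\big(\chi_1\circ\det\otimes\,C^\infty(\SO(V))\big).
\end{equation}

\begin{lemma}\label{lower}
Let $r=2$, and let $\varphi$ belong to a cuspidal representation $\pi$ of
$\Omega(V')$ which is generic at almost all places, with
$\omega_\pi\omega_\sigma=1$ on $\A^\times$. Then
$\int_{[\SO(V')]}f(g)\varphi(g)\,dg=0$ for all $f\in\Theta_k$.
\end{lemma}
\begin{proof}
Choose $v$ as above at which $V'$ is split and $f,\varphi$ are spherical.
Consider the closed set of Satake parameters containing the block
$\chi_1|\cdot|^{1/2},\chi_1|\cdot|^{-1/2}$. A Hecke operator vanishing on this
set kills the spherical vectors for $\SO(V')$ in \eqref{embr}, hence those in
$\Theta_{k,v}$. The parameter of the generic representation $\pi_v^\vee$ is not
in this set, so some such operator acts on the integral by a non-zero scalar.
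\end{proof}

Now let $r=0$, and choose an isometry $V'\simeq-V$ over $F_v$. The Clifford
algebra $C(V)$ is a spin module for $\VV_k$, on which $cc'$ acts by
$x\mapsto cx\tau(c')$. The element $1$ is a pure spinor in the open orbit.
After composing the isometry with a reflection, we may assume that $e^+$ is the
identity on $C_0(V)$. This condition fixes the inner class of the isomorphisms
$\Omega(V)\simeq\Omega(V')$, independently of $v$.

The subgroup $\Delta=\{(c,c^\iota)\}$ of $J$ acts on $C_0(V)$ by conjugation,
so $\lambda=\mu=1$ on $\Delta$. We get a $J$-equivariant embedding
\begin{equation}\label{emb0}
\mathcal I_k\hookrightarrow C^\infty(\Delta\backslash J).
\end{equation}

\subsection{The lift}\label{ss:lift}
Let $V^\circ=\HH^{n-1}\oplus\langle-d,1\rangle$. It is the negative of $V_D$
for split $D$, so $\Omega(V^\circ)=G$. For every $D$,
\[V_D\oplus V^\circ\simeq\HH^{2n-2}\oplus\langle1\rangle\oplus D_0=\VV_n.\]
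We choose this isometry so that the inner class just described is the given one
between $G_D$ and $G$.

Let $(V,V')$ be $(V_D,V^\circ)$ or $(V^\circ,V_D)$. Let $\pi$ be a cuspidal
representation of $\Omega(V')$, generic at almost all places, with
$\omega_\pi\omega_\sigma=1$ on $\A^\times$. For $f\in\Theta_n$ and
$\varphi\in\pi$, define
\[\cM(f,\varphi)(c)=\int_{[\SO(V')]}f(c,gc')\varphi(gc')\,dg,
\qquad(c,c')\in J(\A).\]
If $V'=V^\circ$, this is defined on all of $\Omega(V)(\A)$. Otherwise it is
defined where $N(z(c))$ is totally positive, and we extend it by left
$\Omega(V)(F)$-invariance. It has uniform moderate growth and the central
character of $\pi^\iota=\pi\circ\iota$.

Take Bessel data $(x_i)$ of length $\ell\geq1$ in $V$ and $(x_i')$ of length
$\ell-1$ in $V'$, with $q(x'_\ell)=-q(x_{\ell+1})$. Then
$V_\flat\oplus V'_\flat\simeq\VV_{n-\ell}$.

\begin{proposition}\label{transfer}
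Let $\Psi$ be a cusp form on $\GSpin(V_\flat)$ with central character
$\omega_\sigma$. The following are equivalent.
\begin{enumerate}
\item For all $f\in\Theta_n$ and $\varphi\in\pi$,
\[\int_{[\SO(V_\flat)]}\cM(f,\varphi)^{(\ell)}(h)\overline{\Psi(h)}\,dh=0.\]
\item For all $f\in\Theta_{n-\ell}$ and $\varphi\in\pi$,
\[\int_{[\SO(V_\flat)\times\SO(V'_\flat)]}
f(hh')\overline{\Psi(h)}\varphi^{(\ell-1)}(h')\,dh\,dh'=0.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Call these integrals $\Lambda_0$ and $\Lambda_\ell$. Let $\cB_i$ denote the
Fourier coefficient along rows $i+1,\dots,\ell$ of $V$, followed by integration
against $\overline\Psi$. For $0<i<\ell$ and $f\in\Theta_{n-i}$, realized on
$V_i\oplus V_i'$, put
\[\Lambda_i(f,\varphi)=\int_{[\SO(V_i')]}\int_{[V_i']}
\varphi^{(i-1)}(n(x_i',w)g)\;
\cB_i\big(f(\,\cdot\,n(x_{i+1},-w)g)\big)\,dw\,dg.\]
We show that $\Lambda_i\equiv0$ if and only if $\Lambda_{i+1}\equiv0$, for
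$0\leq i<\ell$.

Expanding $f$ along $\{n(x_{i+1},w):w\in V_i'\}$ gives
\begin{equation}\label{expansion}
\Lambda_i(f,\varphi)=\int_{[\SO(V_i')]}\sum_{y\in V_i'}
\varphi^{(i-1)}_{x_i',y}(g)\;
\cB_{i+1}\big(f_{x_{i+1},\,x_{i+2}+y}(\,\cdot\,g)\big)\,dg,
\end{equation}
where for $i=0$ the first factor is $\varphi(g)$. This converges absolutely,
since the sum of the absolute values of the Fourier coefficients of $f$ has
moderate growth.

By Lemma \ref{fourier}(1), only the $y$ with $q(y)=-q(x_{i+2})$ contribute. The
term $y=0$ vanishes for $i>0$ because $\varphi$ is cuspidal. For $i=0$ it can
occur only if $x_2$ is isotropic. In that case $f_{x_1,x_2}$ restricts to an
element of $\Theta_{n-1}$ on $V_2\oplus V'$, and the term vanishes by Lemma
\ref{lower}.

The remaining $y$ form the orbit of $x'_{i+1}$; let $R$ be its stabilizer. Let
$\Pi$ be the plane spanned by $x_{i+1}$ and $x_{i+2}+x'_{i+1}$. There are two
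cases.
\begin{itemize}
\item If $i+1=\ell$, then $R=\SO(V'_\flat)$ and
$\Pi^\perp/\Pi=V_\flat\oplus V'_\flat$.
\item If $i+1<\ell$, then $R$ is the product of $\SO(V'_{i+1})$ and row $i+1$
of $V'$. There is an isometry $\Pi^\perp/\Pi\simeq V_{i+1}\oplus V'_{i+1}$
which is the identity on $Fx_{i+2}\oplus V_{i+2}\oplus V'_{i+1}$ and sends
$x'_{i+1}$ to $-x_{i+2}$. It carries $n(x'_{i+1},w)$ to $n(x_{i+2},-w)$.
\end{itemize}
Let $f^\flat\in\Theta_{n-i-1}$ be the restriction of
$f_{x_{i+1},\,x_{i+2}+x'_{i+1}}$. In both cases Lemma \ref{fourier}(2) gives
\[\Lambda_i(f,\varphi)=\int_{R(\A)\backslash\SO(V_i')(\A)}
\Lambda_{i+1}\big((gf)^\flat,g\varphi\big)\,dg.\]
This proves one implication.

For the other, translate $f$ by $n(x_{i+1},w)$ with $w\in V_i'(\A)$. This
multiplies the integrand by $\psi(\langle w,g^{-1}x'_{i+1}\rangle)$. If
$\Lambda_i\equiv0$, the integrand thus defines a finite measure on an orbit in
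$V_i'(\A)$ whose Fourier transform is zero. Being continuous, the integrand
vanishes. The $f^\flat$ are dense, so $\Lambda_{i+1}\equiv0$.
\end{proof}

\begin{proposition}\label{cuspidal}
The function $\cM(f,\varphi)$ lies in $\cA_{\pi^\iota}(\Omega(V))$.
\end{proposition}
\begin{proof}
Repeat the preceding computation for any $\ell$ hyperbolic pairs in $V$, with
$x_{\ell+1}=0$ and no integration over $\SO(V_\flat)$. If $V'$ runs out of
isotropic vectors, the sum in \eqref{expansion} is empty. Otherwise we reach
$i=\ell-1$, where $y$ is isotropic and non-zero. The function $f_{x_\ell,y}$ is
invariant under the group $N(y)$ of $V'_{\ell-1}$. Integrating the coefficient
of $\varphi$ over this group gives zero, since it involves the constant term
along the stabilizer of the span of $x_1',\dots,x'_{\ell-1},y$.

So all these degenerate coefficients of $\cM(f,\varphi)$ vanish. Now expand the
constant term along the stabilizer of an isotropic $m$-space along the
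successive rows of $\GL_m$. Every term factors through such a coefficient with
$\ell\leq m$. Hence $\cM(f,\varphi)$ is cuspidal.

Let $\pi_1$ be a cuspidal representation not orthogonal to it. We then have a
non-zero $J(\A)$-invariant form on $\Theta_n\otimes\overline\pi_1\otimes\pi$.
At almost all $v$, Frobenius reciprocity gives an invariant form on
\[\mathrm{ind}_J^{\Omega(V)\times\Omega(V')}(\Theta_{n,v})
\otimes\overline\pi_{1,v}\otimes\pi_v\]
which is non-zero on spherical vectors. By \eqref{emb0}, the first factor is a
subquotient of the space of smooth functions on
$\Delta\backslash(\Omega(V)\times\Omega(V'))\simeq\Omega(V)$. The left and
right actions of the commutative spherical Hecke algebra agree on bi-invariant
functions. This identity passes to subquotients, so
$\pi_{1,v}\simeq\pi_v^\iota$.
\end{proof}

\section{A Siegel--Weil formula for the Klingen Eisenstein series}

Let $W=\HH^2\oplus\langle1\rangle$ and $H=\GSpin(W)\simeq\GSp_4$, so that
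$\VV_2=D_0\oplus W$. The subgroup $P=Q_2\cap H$ is the Klingen parabolic, and
$\delta_P=|b_1/b_2|^2$. Put $I(s)=\Ind_P^H(\sigma[s])$.

The Eisenstein series $\Eis(s,\phi)$ and the intertwining operator
$M(s):I(s)\to I(-s)$ are holomorphic at $s=0$. Let $\mathcal E$ be the space of
$K$-finite forms $\Eis(0,\phi)$, where $K$ is a maximal compact subgroup of
$H(\A)$. For $D\in\cD$, let $\cY_D$ be the span of the functions
\[Y(g)=\int_{[\SO(D_0)]}f(hg)\overline{\Psi(h)}\,dh,\]
with $\Psi\in\sigma^D$ and $K$-finite $f\in\Theta_2$. The improper isometry
$(-1,1)$ of $D_0\oplus W$ centralizes both groups, so $\cY_D$ does not depend
on the orientation.

\begin{theorem}\label{SW}
We have $\mathcal E=\bigoplus_{D\in\cD}\cY_D$.
\end{theorem}
\begin{proof}
\emph{Step 1: constant terms.} For isotropic $x\in W$, the constant term of $f$
along $N(x)\cap H$ is $\sum f_{x,y}$, over the non-zero isotropic $y\in D_0$.
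Each $f_{x,y}$ is invariant under the unipotent stabilizer of $y$ in
$\SO(D_0)$. As $\Psi$ is cuspidal, this constant term of $Y$ is zero.

Let $x_1,x_2$ span the plane stabilized by $P$. The constant term of $f$ along
$P$ is the sum of its coefficients along the unipotent radical of $Q_2$ for the
characters $n(x_j,w)\mapsto\psi(\langle w,y_j\rangle)$, with $y_1,y_2\in D_0$.
Apply Lemma \ref{fourier}(1) to every line in the plane. It shows that a
non-zero term has $Fy_1+Fy_2$ totally isotropic, hence of dimension at most
one. Changing the basis, we may assume $y_1=0$. Lemma \ref{fourier}, applied to
the $f_{x_1,cx_2}$ with $c\in F$, then forces $y_2=0$. Therefore
\[Y_P(g)=\int_{[\SO(D_0)]}f_{Q_2}(hg)\overline{\Psi(h)}\,dh.\]
The restriction of $\Theta_1$ to $\GSpin(D_0)$ is $\sigma^D$. By Proposition
\ref{ikeda}(2), we conclude that $Y_P\in I(0)$ and that $\cY_D\neq0$.

\emph{Step 2: $\cY_D\subset\mathcal E$.} By \eqref{embr} with $r=1$, $Y$ has
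the Hecke eigenvalues of $I(0)$ at almost all places. No cusp form has these
eigenvalues. Indeed, its standard $L$-function
$\zeta^S(s)^2L^S(s,\sigma,\mathrm{Ad})$ would have a double pole at $s=1$,
whereas the poles of such $L$-functions are simple \cite{Ya2}.

Let $z$ be an element of the centre of the enveloping algebra which kills
$I(0)$. Then $zY$ is cuspidal, hence zero. So $Y$ is an automorphic form with
cuspidal support $(P,\sigma[0])$. By Franke's theorem \cite{Fr}, it is the
constant Laurent coefficient at $s=0$ of $\Eis(s,\phi_s)$, for some meromorphic
section $\phi_s$.

Then $Y_P$ is the constant Laurent coefficient of the section
$\tilde\phi_s=\phi_s+M(-s)\phi_{-s}$ of $I(s)$. A pole of $\tilde\phi_s$ would
produce a power of $\log|b_1/b_2|$ in $Y_P$, which Step 1 excludes. So
$Y_P=\tilde\phi_0$, and $M(s)\tilde\phi_s=\tilde\phi_{-s}$ gives
$M(0)Y_P=Y_P$. Hence $Y-\frac12\Eis(0,Y_P)$ is cuspidal, and so it is zero.

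\emph{Step 3: the sum is direct.} Consider the coefficient $Y_{x,y'}$ for an
anisotropic vector $y'$ of $\HH\oplus\langle1\rangle$. Let $\mathcal K$ be the
even Clifford algebra of the plane $y'^\perp$. The coefficient is built from
the $f_{x,y+y'}$ with $y\in D_0$ and $q(y)=-q(y')$. These restrict to elements
of $\Theta_1$ on $y^\perp\oplus y'^\perp\simeq D$. The group
$\GSpin(y'^\perp)=\mathcal K^\times$ acts on them through an embedding
$\mathcal K\hookrightarrow D$ and the representation $\sigma^D$.

If $\mathcal K$ is split, the coefficient is therefore zero unless $D$ is
split. If $\mathcal K$ is a field, its component for a character $\chi$ of
$[\mathcal K^\times]$ is zero unless $\mathcal K$ embeds in $D$ and
$\mathrm{Hom}_{\mathcal K_v^\times}(\sigma_v^D,\chi_v)\neq0$ for all $v$. By
the dichotomy for toric functionals \cite{Wa,Sa}, this holds for at most one
$D$.

So in a relation $\sum_DY_D=0$, all the anisotropic coefficients of each $Y_D$
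vanish. Take an unramified place $v$. Every test function on $(N(x)\cap H)(F_v)$
whose Fourier transform is supported on anisotropic vectors then kills the
module generated by $Y_D$. This module is $I(0)_v$-isotypic. But $I(0)_v$ is an
irreducible principal series, which no non-zero such function kills. Hence
$Y_D=0$.

\emph{Step 4: counting.} For $v\notin\Sigma$, write
$\sigma_v=\chi_1\times\chi_2$. Then $I(0)_v$ is a principal series whose
character takes the values $1$ and $(\chi_1/\chi_2)^{\pm1}$ on the coroots. It
is irreducible by \cite{ST,SV}. For $v\in\Sigma$, the theory of the $R$-group
shows that $I(0)_v$ has at most two summands. If it has two, the normalized
intertwining operator acts on them by opposite signs.

Let $m\leq|\Sigma|$ be the number of reducible places. If $m>0$, then $M(0)$
acts by $-1$ on half of the $2^m$ summands of $I(0)$, and $\Eis(0,\cdot)$
vanishes on these. In all cases $\mathcal E$ has length at most $|\cD|$. It
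contains the direct sum of the $|\cD|$ non-zero modules $\cY_D$, so it equals
that sum.
\end{proof}

\section{The degree $4n$ central $L$-value and the Bessel period}

\subsection{The zeta integral}
Give $V^\circ$ the Bessel datum $(x_i')$ of length $n-3$ whose last vector $e'$
has $q(e')=-d$ and for which $V^\circ_\flat=W$. For a cusp form $\varphi$ on
$G$, put
\[Z(s,\varphi,\phi)=\int_{[\SO(W)]}\varphi^{(n-3)}(h)\,\Eis(h,s,\phi)\,dh.\]
Let $p_1,p_2$ span the plane stabilized by $P$. Let $\GL_{n-1}$ be the general
linear group of the isotropic space with basis $p_1,p_2,x_1',\dots,x'_{n-3}$,
and let $U^-$ be its lower unipotent block of type $(2,n-3)$.

We use the following result of \cite{ACS}; for $n=3$ it is
\cite[Theorem C]{CG}. The integral vanishes unless $\pi$ is generic. For
generic $\pi$ and factorizable data unramified outside $S$,
\begin{equation}\label{RS}
\begin{aligned}
Z(s,\varphi,\phi)&=\frac{L^S(s+\frac12,\pi\times\sigma)}
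{L^S(2s+1,\sigma,\mathrm{Ad})}\prod_{v\in S}Z_v(s),\\
Z_v(s)&=\int_{F_v^\times N_H\backslash H(F_v)}W_{\phi_v,s}(h)
\int_{U^-(F_v)}W_v(uh)\,du\,dh.
\end{aligned}
\end{equation}
Here $N_H$ is a maximal unipotent subgroup of $H(F_v)$, $W_v$ is a Whittaker
function of $\pi_v$ for the above basis, and $W_{\phi_v,s}$ is the section with
values in the Whittaker model of $\sigma_v$. The denominator is finite and
non-zero at $s=0$.

\begin{lemma}\label{localRS}
For each $v$, some finite sum of integrals $Z_v(s)$ is entire and non-zero at
$s=0$.
\end{lemma}
\begin{proof}
We first show, by the usual Kirillov model argument (cf.\ \cite{Ja}), that for
$m\leq n-1$ the restrictions of the $W_v$ to $\GL_m$ contain
$C_c^\infty(N_m\backslash\GL_m,\psi)$. Let $P_m$ be the mirabolic subgroup, and
$B_m$ the group of matrices which differ from $1$ only in the last row.

Right translation by an element $u$ of the $(m+1)$-st column multiplies
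$W_v(g)$ by $\psi(g_m\cdot u)$, where $g_m$ is the last row of $g$. For $m=n-1$
the elements $n(u,e')$ play the role of this column. Let
$\xi,\eta\in C_c^\infty(B_m)$. Convolving along the column and along $B_m$, we
obtain a Whittaker function whose restriction is supported on $P_mB_m$ and is
given there by
\[pb\mapsto\xi(b)\int_{B_m}W_v(pb')\eta(b')\,db'.\]
The claim follows by induction on $m$, the Dixmier--Malliavin theorem, and a
partition of unity.

Now take $\phi_v$ supported on $PN_P^-$, and given on $N_P^-$ by a test
function $\xi$ times a fixed vector $W_\sigma$. Then
\[Z_v(s)=\int_{N_2\backslash\GL_2}W_\sigma(a)|\det a|^{s-1}
\int_{U^-}(\xi*W_v)(ua)\,du\,da.\]
By Dixmier--Malliavin, every Whittaker function is a finite sum of functions
$\xi*W_v$. Choose one whose restriction to $\GL_{n-1}$ is a bump function near
$N_{n-1}$.
\end{proof}

In particular, $L^S(s,\pi\times\sigma)$ is holomorphic at $\frac12$.

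\subsection{Proofs of Theorem \ref{B} and Corollary \ref{C}}

\begin{proof}[Proof of Theorem \ref{B}]
By \eqref{RS}, Lemma \ref{localRS} and continuity, some $\varphi^{(n-3)}$ pairs
non-trivially with $\mathcal E$. By Theorem \ref{SW}, it pairs non-trivially
with $\cY_D$ for some $D\in\cD$.

Apply Proposition \ref{transfer} with $(V,V')=(V_D,V^\circ)$ and $\ell=n-2$. It
gives $\cB(\cM(f,\varphi),\overline\Psi)\neq0$ for some $f\in\Theta_n$,
$\varphi\in\pi$ and $\Psi\in\sigma^D$. By Proposition \ref{cuspidal} and Lemma
\ref{complement}, $\cB(\cdot,\overline\Psi)$ is non-zero on a cuspidal
representation $\pi_1$ nearly equivalent to $\pi^\iota$.

The automorphism $\iota$ fixes unipotent elements and acts on $D^\times$ by
$h\mapsto h/\Nrd h$. It therefore carries $\overline{\sigma^D}$ to $\sigma^D$,
and we can take $\pi'=\pi_1^\iota$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Take $n=4$ and $d=1$, so that $C_0(V_D)=M_4(D)\times M_4(D)$. By triality
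\cite[\S42]{KMRT}, projection to one factor is a surjection $G_D\to\GSO_4(D)$
with kernel $\GL_1$. It carries the Bessel subgroup, which is attached to the
nilpotent orbit $[5,1^3]$, to the subgroup $D^\times\ltimes U$ attached to an
orbit $[4,4]$. The latter defines Model 8. On dual groups, the standard
representation pulls back to the corresponding half-spin representation. Now
apply Theorem \ref{B} to the pullback of $\pi$. The resulting $\pi'$ has the
same central character, so it descends to $\GSO_4(D)$.
\end{proof}

\subsection{The converse for $n=3$}
From now on $n=3$ and $E=F(\sqrt d)$ is a field. The space $Fe\oplus D_0$ is
similar to the space $\mathrm{Herm}$ of Hermitian elements of $B$, with the
reduced norm. The exceptional isomorphism \cite[\S15.D]{KMRT} identifies $G_D$
with
\[\GU(W_D)=\left\{g\in\GL_2(B):
g\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)g^*=\nu(g)
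\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)\right\},\]
and $L^S(s,\pi\times\sigma)$ with
$L^S(s,\pi\otimes\sigma,\wedge^2\otimes\std_2)$. Write
$n(b)=\left(\begin{smallmatrix}1&b\\&1\end{smallmatrix}\right)$. Up to rational
conjugation, $\cB$ is the generalized Shalika period
\[\cB(\varphi,\Psi)=\int_{[D^\times/\GL_1]}\int_{[\mathrm{Herm}]}
\varphi(n(b)\diag(h,h))\,\psi(\Trd b)\,\Psi(h)\,db\,dh.\]

\begin{proposition}\label{converseB}
Suppose that the packet of $\pi$ is tempered and that
$L^S(\frac12,\pi\times\sigma)=0$. Then $\cB$ vanishes on
$\cA_\pi(G_D)\otimes\sigma^D$ for every $D\in\cD$.
\end{proposition}
\begin{proof}
For $n=3$ the group $U^-$ is trivial. Let $\vartheta<\frac12$ bound the
exponents of $\sigma_v$, and let $W_v$ be tempered. In the Iwasawa
decomposition, the integrand of $Z_v(s)$ at $\diag(ab,b,1,a^{-1})$ is bounded
by a Schwartz function of $(a,b)$ times
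$|a|^{2s+1-\epsilon}|b|^{s+1/2-\vartheta-\epsilon}$. So $Z_v$ is holomorphic at
$0$.

By \eqref{RS}, $Z(0,\cdot,\cdot)$ vanishes on every cuspidal
$\pi_1\subset\cA_\pi(G)$. By Theorem \ref{SW} and Proposition \ref{transfer},
$\cB(\cdot,\overline\Psi)$ vanishes on the lifts to $G_D$ of all these $\pi_1$.

Let $\pi_2\subset\cA_{\pi^\iota}(G_D)$ be irreducible and orthogonal to these
lifts. By Proposition \ref{cuspidal}, the lift of $\overline\pi_2$ to $G$ lies
in $\overline{\cA_\pi(G)}$. It is also orthogonal to this space, so it is zero.
Apply Proposition \ref{transfer} with $(V,V')=(V^\circ,V_D)$ and $\ell=n-1$.
Here $V_\flat$ is a line and $V'_\flat=D_0$, so we find that $\cB$ vanishes on
$\overline\pi_2\otimes\sigma^D$.

Replacing $\psi$ by $\overline\psi$ amounts to a rational conjugation. So Lemma
\ref{complement} shows that $\cB(\cdot,\overline\Psi)$ vanishes on
$\cA_{\pi^\iota}(G_D)$. It remains to apply $\iota$.
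\end{proof}

\section{The degree $20$ central $L$-value and the unitary linear period}

\subsection{Theta lifts}
Let $U_D$ be the kernel of $\nu$ on $G_D$. Put $N=\{n(b)\}$,
$m(a)=\diag(a,a^{*-1})$ and $|a|=|\Nrd a|_{\A_E}$. Let $X$ be a Hermitian space
of rank $r$ over $B$. The Weil representation with trivial splitting characters
\cite{Ku,Ya1} acts on $\cS(X(\A))$. It extends to the pairs
$(g,h)\in G_D\times\GU(X)$ with $\nu(g)=\nu(h)$, and it satisfies
\begin{gather*}
\omega(m(a))\Phi(x)=|a|^r\Phi(xa),\qquad
\omega(n(b))\Phi(x)=\psi(\Trd(b\,(x,x)))\Phi(x),\\
\omega(\diag(1,\nu(h)),h)\Phi(x)=|\nu(h)|^{-2r}\Phi(h^{-1}x).
\end{gather*}
Let $\theta(g,h;\Phi)$ be the theta kernel.

Hermitian forms over $B$ satisfy the Hasse principle \cite[Chapter 10]{Sch}.
Hence every totally positive element of $F^\times$ or $\A^\times$ is a
similitude factor of $X$. By real approximation, we may compute all integrals
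over automorphic quotients on the part where $\nu$ is totally positive.

For $X=X_t$ and cusp forms $\varphi$ on $G_D$ and $\varphi'$ on $\GU(X_t)$, put
\begin{align*}
\theta(\Phi,\varphi)(h)&=\int_{[U_D]}\theta(g_1g,h;\Phi)\varphi(g_1g)\,dg_1,\\
\theta^*(\Phi,\varphi')(g)&=\int_{[\U(X_t)]}
\overline{\theta(g,h_1h;\Phi)}\varphi'(h_1h)\,dh_1.
\end{align*}

\begin{lemma}\label{theta}
If $\varphi$, resp.\ $\varphi'$, lies in a cuspidal representation nearly
equivalent to $\pi$, then its lift lies in $\cA_\pi(\GU(X_t))$, resp.\
$\cA_\pi(G_D)$.
\end{lemma}
\begin{proof}
By the tower property \cite{Ra}, the constant terms of the lifts are built from
lifts to smaller spaces. At a split place, these would put $\pi_v$ in
correspondence with a representation of $\GL_2$ or $\GL_0$. Its Satake
parameter would then contain $q^{1/2}$ and $q^{-1/2}$, contrary to genericity.
So the lifts are cuspidal.

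They preserve the central character, and the unramified correspondence in equal
rank preserves Satake parameters for the isometry groups
\cite[Appendix]{Liu}. This suffices at split places. At an inert place, it
remains to treat the Hecke operator $T$ of $\diag(1,\varpi)$.

Let $\Phi_0$ be the characteristic function of $L^2$, where $L$ is a self-dual
lattice in the Hermitian $4$-space attached to $X_t$. Take $h_0$ with
$\nu(h_0)=\varpi$, and put $L_1=h_0L$. We claim that
\[\sum_{\gamma\in T/K}\omega(\gamma,h_0)\Phi_0(x)=
\#\{L'\text{ self-dual}:L_1\subset L'\subset\varpi^{-1}L_1,\ x\in L'^2\}.\]
Both sides vanish unless $x\in(\varpi^{-1}L_1)^2$ and $(x,x)$ is integral. For
such $x$, let $\bar x:\mathbf F_{q^2}^2\to\varpi^{-1}L_1/L_1$ be its reduction.

The cosets on the left are represented by the $n(b)m(a)\diag(1,\varpi)$, where
$a$ corresponds to a subspace $A\subset\mathbf F_{q^2}^2$ of codimension $j$,
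and $b$ takes $q^{j^2}$ values. Each contributes $q^{4-4j}$ if
$A\subset\ker\bar x$, and $0$ otherwise. So the left side is
$\sum_{A\subset\ker\bar x}q^{(\dim A)^2}$. For $\bar x$ of rank $2,1,0$, this
is $1$, $1+q$, $(1+q)(1+q^3)$. These are the numbers of Lagrangians containing
the image of $\bar x$, which proves the claim. It says that the action of $T$
on the kernel in $g$ equals that of its adjoint in $h$. So the lifts preserve
the eigenvalue of $T$.
\end{proof}

\begin{lemma}\label{back}
If $\theta^*$ vanishes on a cuspidal representation $\pi'$ of $\GU(X_t)$, then
$\cP$ vanishes on $\pi'\otimes\sigma^D$.
\end{lemma}
\begin{proof}
The vectors with $(x,x)=1$ form the $\U(X_t)(F)$-orbit of $x_0=(1,0)$.
Unfolding gives
\[\cB(\theta^*(\Phi,\varphi'),\Psi)=
\int_{\U(\langle t\rangle)(\A)\backslash\U(X_t)(\A)}
\overline{\Phi(h^{-1}x_0)}\,\cP(h\varphi',\Psi)\,dh.\]
The orbit is closed, so $\Phi$ restricts to an arbitrary test function on it.
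\end{proof}

\subsection{A Siegel--Weil formula}
Let $I_2(s)$ be the representation of $U_D(\A)$ on the sections satisfying
$\phi(n(b)m(a)g)=|a|^{s+1}\phi(g)$. We extend them to $G_D(\A)$ by the same
power of the modulus character, and write $\Eis_2(s,\phi)$ for their Eisenstein
series. It is holomorphic at $0$. For $\Phi\in\cS(\langle t\rangle(\A))$, the
function $\phi_\Phi(g)=\omega(g)\Phi(0)$ lies in $I_2(0)$. Let $R(t_v)$ be the
local image of $\Phi\mapsto\phi_\Phi$.

If $\U(\langle t\rangle)$ is anisotropic, call every $\Phi$ \emph{regular}.
Otherwise $B$ is split. In that case, for each $\Phi$ there is a Hecke operator
$\alpha$ of $\U(\langle t\rangle)$ at one finite place, with integral $1$, such
that $\theta(g,h;\omega(\alpha)\Phi)$ decreases rapidly in $h$ \cite{Ic}. We
call $\omega(\alpha)\Phi$ regular. It has the same section as $\Phi$.

The following is a case of \cite{Ic,Ya1}. We include the short proof of the
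form we need.

\begin{proposition}\label{SW2}
There is a constant $c_t\neq0$ such that, for regular $\Phi$ and
$\nu(g)=\nu(h)$,
\[\Eis_2(g,0,\phi_\Phi)=
c_t\int_{[\U(\langle t\rangle)]}\theta(g,h_1h;\Phi)\,dh_1.\]
Every $K$-finite $\Eis_2(0,\phi)$ is a finite sum of such series.
\end{proposition}
\begin{proof}
After translating $\Phi$, we may work on $U_D$. Each $I_{2,v}(0)$ is the sum of
the $R(t_v)$. For non-split $v$ this is in \cite{KS,LZ}, and for split $v$ the
representation is irreducible.

At a finite place $v$ split in $E$ and $D$, the module $I_{2,v}(0)$ is the space
of $\U(\langle t_v\rangle)$-coinvariants of $\omega_v$ \cite{KS}. It has
non-zero twisted Jacquet modules for non-degenerate characters of $N$. So, as
in Step 3 of Theorem \ref{SW}, an $I_{2,v}(0)$-isotypic space of automorphic
functions is zero if its coefficients of invertible index vanish.

Let $T\in\mathrm{Herm}$ be invertible. A
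$\U(\langle t_v\rangle)$-invariant distribution on which $N$ acts by the
character of index $T$ is a multiple of the invariant measure on the smooth
fibre $\{x:x^*t_vx=T\}$. This fibre is empty or a single orbit. Hence the
$T$-coefficient of $\Eis_2(0,\cdot)$ vanishes on $\otimes R(t_v)$ unless
$\langle t_v\rangle\simeq\langle T\rangle$ for all $v$. This proves the last
assertion.

By the Hasse principle, the $T$ which occur for a global $t$ form one orbit
under $m(B^\times)$. So the invertible coefficients of the two sides are
proportional with a single constant $c_t$, and the formula follows.

Finally, the $t$-coefficient of $\Eis_2(0,\phi)$ is a product of finitely many
local Fourier integrals divided by $L^S(1,\eta_{E/F})\zeta^S(2)$, for large
$S$. It is non-zero for suitable sections supported in the big cell. Only
$\otimes R(t)$ contributes to it, so $c_t\neq0$.
\end{proof}

\subsection{An integral for the standard $L$-function}\label{ss:newway}
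Let $\pi_1\subset\cA_\pi(G_D)$ be cuspidal. Let $\mathcal R$ be the group of
pairs in $G_D\times\GU(\langle1\rangle)$ with equal similitude factor. For
$\varphi\in\pi_1$, $\Psi\in\sigma^D$ and $\Phi\in\cS(\langle1\rangle(\A))$, put
\[\cZ(s)=\int_{\A_E^\times\mathcal R(F)\backslash\mathcal R(\A)}
\varphi(g)\Psi(h)\,\theta(g,h;\Phi)\,\Eis_2(g,s,\phi)\,d(g,h).\]
This is holomorphic at $0$. It extends continuously in $\Phi\otimes\phi$ to the
completed tensor product, whose elements we view as sections $\Xi$ with values
in $\cS(B_\A)$.

\begin{proposition}\label{newway}
\leavevmode
\begin{enumerate}
\item If $\cB|_{\pi_1\otimes\sigma^D}\not\equiv0$ and
$L^S(\frac12,\pi,\std)\neq0$, then $\cZ(0)\neq0$ for some data.
\item If $\pi_1$ is tempered, the converse holds.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Unfolding.} Unfold the Eisenstein series and then the theta series. For
non-invertible $x$, the function $\omega(g,h)\Phi(x)\phi(g)$ is left invariant
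under the unipotent radical of a proper parabolic subgroup. Such $x$ contribute
zero because $\varphi$ is cuspidal. The invertible $x$ form one orbit, so for
$\mathrm{Re}(s)\gg0$,
\begin{equation}\label{unfold}
\cZ(s)=\int_{N(\A)\backslash U_D(\A)}\cB(g\varphi,\Psi)\,
\big(\omega(g)\Xi(g)\big)(1)\,dg.
\end{equation}
In particular, $\cZ\equiv0$ if $\cB$ vanishes on $\pi_1\otimes\sigma^D$.

\emph{Reduction to the doubling integral.} We argue locally with
Fourier--Jacobi coefficients, as in \cite{Ik1}. Let $I_4(s)$ be the Siegel
principal series of $\U(W_D\oplus W_D)$. Let $n_j(\cdot)$ and $w_j$ be the
unipotent and Weyl elements of the $j$-th copy of $U_D$. Let $u(x)$ be the
element $\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$ of the
Siegel Levi subgroup. For $\mathcal F\in I_4(s)$ and $g$ in the second copy,
set
\[\mathcal F^\sharp(g,x)=\int_{\mathrm{Herm}}
\mathcal F(w_1n_1(z)u(x)g)\,\psi(-\Trd z)\,dz.\]
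Matrix multiplication gives
\[\mathcal F^\sharp(m(a)g,x)=|a|^{s+2}\mathcal F^\sharp(g,xa),\qquad
\mathcal F(w_1u(x)n_2(b)g)=\mathcal F(w_1n_1(xbx^*)u(x)g).\]
Hence $\Xi_{\mathcal F}(g)=\omega(g)^{-1}\mathcal F^\sharp(g,\cdot)$ transforms
as a section of $I_2(s)$. Moreover, with $\delta=w_1u(1)$,
\begin{equation}\label{doubling}
\int_{N\backslash U_D}\cB(g\varphi,\Psi)\mathcal F^\sharp(g,1)\,dg
=\cB(\pi_1(\mathcal F)\varphi,\Psi),\qquad
\pi_1(\mathcal F)=\int_{U_D}\mathcal F(\delta g)\pi_1(g)\,dg.
\end{equation}
The element $\delta$ represents the open $U_D\times U_D$-orbit, so
$\pi_1(\mathcal F)$ is the doubling zeta operator.

\emph{Unramified places.} Put
$b_m(s)=\prod_{j=1}^mL(2s+j,\eta_{E/F}^{m-j})$, and let $\mathcal F$ be
spherical. Then $\mathcal F^\sharp(1,\cdot)$ is fixed by the integral
Heisenberg group, so it is a multiple of the characteristic function of the
maximal order. The multiple is the unramified Whittaker integral
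$\mathcal F^\sharp(1,0)=b_{2,v}(s+1)^{-1}$. By \cite{Li}, $\pi_1(\mathcal F)$
acts on the spherical vector by $L(s+\frac12,\pi_v,\std)/b_{4,v}(s)$.

Let $S'\supset S$ be large. Take $\Xi=\Xi_{\mathcal F}$ at $S'$ and spherical
data elsewhere. Since $b_4(s)=b_2(s)b_2(s+1)$, applying \eqref{doubling} to
\eqref{unfold} one place at a time gives
\begin{equation}\label{euler}
\cZ(s)=\frac{L^{S'}(s+\frac12,\pi,\std)}{b_2^{S'}(s)}\,
\cB\big(\pi_1(\mathcal F_{S'})\varphi,\Psi\big).
\end{equation}
The number $b_2^{S'}(0)$ is finite and non-zero. For $v\notin S$, the
representation $\pi_v$ is unitary and generic, so $L(\frac12,\pi_v,\std)$ is
finite. Thus passing from $S$ to $S'$ does not affect vanishing at the centre.

\emph{The places in $S'$.} Take $\mathcal F$ supported in the big cell, and
given there by a test function $\xi(z,x,b)$ of the Hermitian matrix
$\left(\begin{smallmatrix}z&x\\x^*&b\end{smallmatrix}\right)$, independent of
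$s$. Then $\mathcal F^\sharp$ is supported in the big cell of $U_D$, and
\[\mathcal F^\sharp(w_2n_2(b),x)=\int\xi(z,\pm x,b)\,\psi(-\Trd z)\,dz.\]
So $\Xi_{\mathcal F}$ is an entire section with values in $\cS(B_{S'})$. By a
partition of unity, these sections and their $U_D$-translates span a dense
subspace at $s=0$.

For (1), choose $\xi$ supported near a point of the open orbit. Then
$g\mapsto\mathcal F(\delta g)$ has compact support, is entire in $s$, and
approximates a Dirac measure. So the last factor of \eqref{euler} can be made
entire and non-zero at $0$.

For (2), recall that $\mathcal F(\delta g)$ is integrable against the
Harish-Chandra function for $\mathrm{Re}(s)>-\frac12$ \cite{Ya2}. The same
holds for its left derivatives, which again come from sections. For tempered
$\pi_1$, the vector $\pi_1(\mathcal F)\varphi$ is therefore smooth and
holomorphic near $0$. If $L^S(\frac12,\pi,\std)=0$, then \eqref{euler} shows
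that $\cZ(0)$ vanishes on a dense set of data, hence identically.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Both factors of $L^S(s,\pi\otimes\sigma,\rho_X)$ are holomorphic at $\frac12$,
by Lemma \ref{localRS} and by \cite{Ya2}. So the central value is non-zero
exactly when both factors are non-zero there.

Let $\Phi'\in\cS(\langle t\rangle(\A))$ be regular, and take $\phi$ with value
$\phi_{\Phi'}$ at $s=0$. Proposition \ref{SW2} and Fubini's theorem give the
seesaw identity
\begin{equation}\label{seesaw}
\cZ(0)=c_t\,\cP\big(\theta(\Phi\otimes\Phi',\varphi),\Psi\big),
\end{equation}
for compatible measures. Neither side changes when $\Phi'$ is replaced by
$\omega(\alpha)\Phi'$. Hence \eqref{seesaw} holds for all $\Phi'$.

Suppose that the central value is non-zero. Theorem \ref{B} gives $D\in\cD$ and
a cuspidal $\pi_1\subset\cA_\pi(G_D)$ with a non-zero Bessel period. By
Proposition \ref{newway}(1) and continuity, $\cZ(0)\neq0$ for some $\Phi$ and
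some $K$-finite $\phi$. By Proposition \ref{SW2}, we may take
$\phi=\phi_{\Phi'}$ for some $t$. Then \eqref{seesaw} and Lemma \ref{theta}
show that $\cP(\cdot,\Psi)$ is non-zero on $\cA_\pi(\GU(X_t))$. Lemma
\ref{complement} gives the required $\pi'$, which proves (1).

Now suppose that the packet of $\pi$ is tempered and that the central value is
zero. Fix any $(D,t)$ with $D\in\cD$. By Propositions \ref{converseB} and
\ref{newway}(2), $\cZ(0)$ vanishes identically for every cuspidal
$\pi_1\subset\cA_\pi(G_D)$. The functions $\Phi\otimes\Phi'$ span a dense
subspace of $\cS(X_t(\A))$. So by \eqref{seesaw}, $\cP(\cdot,\Psi)$ vanishes on
the theta lifts of all these $\pi_1$.

Let $\pi'\subset\cA_\pi(\GU(X_t))$ be irreducible and orthogonal to these
lifts. By Lemma \ref{theta}, $\theta^*(\pi')$ lies in $\cA_\pi(G_D)$. It is
also orthogonal to this space, so it is zero. By Lemma \ref{back},
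$\cP(\cdot,\Psi)$ vanishes on $\pi'$. Lemma \ref{complement} now shows that it
vanishes on all of $\cA_\pi(\GU(X_t))$, which proves (2). \qed

\end{document}
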